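\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Om}{\Omega}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Growth of Bergman kernels and log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of growth of the Bergman kernel at an arbitrary boundary point of a smoothly bounded pseudoconvex domain of $\C^n$. The nontangential growth exponent exists, is rational, and equals twice a log canonical threshold of the defining function. We deduce the order of growth, in Ces\`aro mean, of the Bergman kernels of the powers of an ample line bundle with a semipositive metric, at every point, however degenerate the curvature is there.
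\end{abstract}

\section{Introduction}

For large powers of a Hermitian line bundle with nondegenerate curvature, the projector onto the lowest Landau level is well understood. Its kernel has an asymptotic expansion \cite{MaMa}, and it belongs, together with the resolvent, to the semiclassical Heisenberg calculus of Charles \cite{Ch}. These descriptions come from freezing the curvature at a point, which produces a harmonic oscillator. Where the curvature degenerates, no general model operator is available, and the size of the kernel is known only under structural assumptions. Here we compute its exponent without such assumptions.

The question has two classical forms, related by passing to the disc bundle.
\begin{enumerate}
\item Let $M$ be a compact complex manifold with a volume form, and $L\to M$ an ample line bundle with a smooth metric of semipositive curvature. How fast does
\[
B_k(x)=\sup\bigl\{|s(x)|^2 :\ s\in H^0(M,L^k),\ \|s\|_{L^2}=1\bigr\}
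\]
grow with $k$?
\item Let $\Om\subset\C^n$, $n\geqslant 2$, be a bounded pseudoconvex domain with smooth boundary, and $\delta(z)$ the distance to $\partial\Om$. How fast does
\[
K(z)=\sup\bigl\{|F(z)|^2:\ F \text{ holomorphic on }\Om,\ \|F\|_{L^2}=1\bigr\}
\]
grow as $z$ approaches a boundary point?
\end{enumerate}

The second question was answered at strongly pseudoconvex points by H\"ormander \cite{Ho} and Fefferman \cite{Fe}. At points of finite type, it was answered in $\C^2$ by Catlin \cite{Ca89}, for convex domains by McNeal \cite{McN}, and in the $h$-extendible case by Boas, Straube and Yu \cite{BSY}. Kamimoto \cite{Ka} treated torus invariant models with Newton polyhedra. Herbort \cite{He83} showed that logarithmic factors occur in $\C^3$, and Diederich and Herbort \cite{DH} compared the growth exponent with the multitype. For the first question, expansions at degenerate points were obtained by Cho, Kamimoto and Nose \cite{CKN} for torus invariant models, by Marinescu and Savale \cite{MS} on curves, and by Chiang \cite{Chi} under a ``good finite type'' condition. As far as we know, even the existence of a growth exponent was open for $n\geqslant3$.

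\subsection*{The threshold of a real function}

A \emph{divisor over} $p\in\C^n$ is a prime divisor $E$ in a smooth modification $\pi$ of a neighborhood of $p$, such that $\pi(E)=\{p\}$. Near a general point of $E$, choose coordinates $(s,y)\in\C\times\C^{n-1}$ with $E=\{s=0\}$. The Jacobian of $\pi$ vanishes to order $A(E)-1$ along $E$, which defines the log discrepancy $A(E)$.

For a smooth real function $u$ vanishing at $p$, let $\ord_E u$ be the supremum of the integers $\mu$ such that $u\circ\pi=O(|s|^\mu)$. Set
\begin{equation}\label{eq:lct}
\lct_p(u)=\inf_E\frac{A(E)}{\ord_E u}.
\end{equation}
This depends only on the Taylor series of $u$, so it makes sense for formal series. Only complex modifications are allowed, so it is not the real log canonical threshold. For an ideal of holomorphic germs, the same formula gives the usual log canonical threshold.

\subsection*{Growth of the Bergman kernels}

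\begin{theo}\label{theo:domain}
Let $\Om\subset\C^n$ be a bounded pseudoconvex domain with smooth defining function $r$. Let $p\in\partial\Om$ and $\gamma=2\lct_p(r)$. Then $\gamma$ is rational, and for every $\eta>0$:
\begin{enumerate}
\item there is $C$ such that $K(z)\geqslant C^{-1}\delta(z)^{-\gamma+\eta}$ for all $z\in\Om$ close to $p$;
\item for every $a>1$, there is $C$ such that $K(z)\leqslant C\delta(z)^{-\gamma-\eta}$ for all $z\in\Om$ close to $p$ with $|z-p|\leqslant a\,\delta(z)$. If $p$ has finite D'Angelo type, this holds with $\eta=0$.
\end{enumerate}
In particular, as $z\to p$ nontangentially,
\[
\frac{\log K(z)}{\log(1/\delta(z))}\longrightarrow 2\lct_p(r).
\]
\end{theo}

For line bundles, write $|e|^2=\exp(-\phi)$ for a holomorphic frame $e$ near $x$. Let $D$ be the Taylor series of $\phi$ at $x$ with the pure terms $z^\alpha$ and $\bar z^\alpha$ removed.

\begin{theo}\label{theo:bundle}
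Let $L\to M$ be an ample line bundle with a smooth semipositive metric. Let $x\in M$ and $c=2\lct_x(D)$. Then $c$ is rational and
\[
B_k(x)\leqslant k^{c+o(1)},\qquad \sum_{j=1}^kB_j(x)=k^{c+1+o(1)}.
\]
In particular $\limsup_k \log B_k(x)/\log k=c$. If the norm of some local holomorphic frame of $L$ has a local maximum at $x$, then $B_k(x)=k^{c+o(1)}$.
\end{theo}

The upper bounds are mean value inequalities. For the lower bound, we construct bounded plurisubharmonic weights on the strips $\{|r|\leqslant\delta\}$, in the spirit of Catlin \cite{Ca87}, but with a large Monge--Amp\`ere determinant. As in Gaveau's work \cite{Ga}, such a weight is the value function of a control problem for conformal martingales.

The main step is to localize these martingales. Up to a loss $\delta^\eta$, we may assume that they stay in a set where the generators of one of D'Angelo's ideals \cite{DA} are small. To prove this, we rescale all polynomials of bounded degree at once and pass to a limit. The limit is governed by a rigidity theorem for martingales on algebraic sets, which builds on an argument of Diederich and Forn\ae ss \cite{DF78}.

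\begin{rem}
1. If $\phi=\sum|g_j|^2$ with $g_j$ holomorphic and $g_j(x)=0$, then $c$ is the log canonical threshold of the ideal $(g_j)$. For Herbort's domain $\re w+|z_1|^6+|z_1z_2|^2+|z_2|^6<0$ we get $\gamma=3$. There $K$ is of order $\delta^{-3}/\log(1/\delta)$, so $\eta$ cannot be removed from the lower bound.

2. We do not determine the logarithmic factors. Nor do we prove the lower bound $B_k(x)\geqslant k^{c-o(1)}$ for each individual $k$ without the last hypothesis of Theorem \ref{theo:bundle}.
\end{rem}

\subsubsection*{Outline of the paper}
Section \ref{sec:ideals} expresses the threshold through ideals, and proves its rationality and the upper bound for $K$. Section \ref{sec:mart} contains the rigidity theorem, and Section \ref{sec:loc} the localization of martingales. The lower bound for $K$ is proved in Section \ref{sec:lower}. Line bundles are treated in Section \ref{sec:bundles}.

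\section{Divisors and ideals}\label{sec:ideals}

We take $p=0$. We write $\mm$ for the maximal ideal at $0$ and $\B$ for the closed unit ball in any dimension. By pseudoconvexity, near $0$ and for all $\xi\in\C^n$,
\begin{equation}\label{eq:levi}
\sum r_{a\bar b}\,\xi_a\bar\xi_b\geqslant-C\bigl(|r|\,|\xi|^2+|\partial r(\xi)|\,|\xi|\bigr).
\end{equation}
Plurisubharmonic functions satisfy \eqref{eq:levi} as well.

For an $\mm$-primary ideal $I$ with generators $F_i$, the infimum defining $\lct(I)$ is attained. It equals the supremum of the $c$ such that $(\sum|F_i|^2)^{-c}$ is integrable near $0$. We will use the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK}:

\begin{itemize}
\item[(DK)] Let $\psi_j\to\psi$ in $L^1_{\rm loc}$ be plurisubharmonic functions. If $e^{-c'\psi}$ is integrable near $0$ and $0<c<c'$, then the integrals of $e^{-c\psi_j}$ over a fixed neighborhood of $0$ are bounded for large $j$.
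\end{itemize}

Let $r$ be any smooth real function satisfying \eqref{eq:levi} and $r(0)=0$. Following \cite{DA}, write its Taylor polynomial of degree $d$ as
\begin{equation}\label{eq:decomp}
2\re h+|f|^2-|g|^2,
\end{equation}
where $h:\C^n\to\C$ and $f,g:\C^n\to\C^N$ are holomorphic polynomials vanishing at $0$. For a unitary matrix $U$, set
\[
I_U=(h)+(f-Ug)^2+\mm^d,
\]
where $(f-Ug)$ is the ideal generated by the components of $f-Ug$.

\begin{lemme}\label{lem:ideals}
For any divisor $E$ over $0$,
\[
\max_U\ \ord_E I_U=\min(\ord_E r,\ d\ord_E\mm).
\]
\end{lemme}

\begin{proof}
Expand $h\circ\pi=\sum_{a\geqslant1}h_a(y)s^a$, and similarly $f\circ\pi$ and $g\circ\pi$. Up to degree $d\ord_E\mm$ in $(s,\bar s)$, the expansion of $r\circ\pi$ is
\begin{equation}\label{eq:exp}
2\re\sum_a h_as^a+\sum_{a,b\geqslant1}\bigl(\langle f_a,f_b\rangle-\langle g_a,g_b\rangle\bigr)s^a\bar s^b.
\end{equation}
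Let $\mu=\min(\ord_Er,d\ord_E\mm)$. Then $h_a=0$ for $a<\mu$. By polarization, $\langle f_a(y),f_b(y')\rangle=\langle g_a(y),g_b(y')\rangle$ for all $a,b<\mu/2$ and all $y,y'$. So there is a unitary $U$ with $f_a=Ug_a$ for $a<\mu/2$, and $\ord_EI_U\geqslant\mu$.

Conversely, suppose $\ord_EI_U>\mu$ for some $U$. Since $\mm^d\subset I_U$, we have $\mu=\ord_Er<d\ord_E\mm$. Fix $y$ and let $P(s)$ be the homogeneous part of degree $\mu$ of \eqref{eq:exp}. Applied along $s\mapsto\pi(s,y)$, \eqref{eq:levi} gives $\Delta(r\circ\pi)\geqslant-C|s|^{\mu-1}$. Hence $P$ is subharmonic. Its circle averages vanish, because $f_{\mu/2}=Ug_{\mu/2}$ when $\mu$ is even. So $P$ is harmonic, and then zero since $h_\mu=0$. As this holds for all $y$, it contradicts $\mu=\ord_Er$.
\end{proof}

\begin{cor}\label{cor:rational}
As $d\to\infty$, $\min_U\lct(I_U)$ decreases to $\lct_0(r)$, which is rational. If $0$ is a point of finite type of $\{r=0\}$, the infimum \eqref{eq:lct} is attained.
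\end{cor}

\begin{proof}
The minimum over $U$ is attained by (DK). By Lemma \ref{lem:ideals}, it equals $\inf_E A(E)/\min(\ord_Er,d\ord_E\mm)$, which gives the convergence. In a fixed dimension, any limit of log canonical thresholds of ideals on smooth varieties is rational \cite{dFM}.

If the type is at most $d$, testing on a general curve $s\mapsto\pi(s,y)$ gives $\ord_Er\leqslant d\ord_E\mm$ for all $E$. A divisor computing $\min_U\lct(I_U)$ then computes $\lct_0(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:domain}, second assertion]
Let $E$ be a divisor over $0$ and $\mu=\ord_Er$. We choose the coordinates $(s,y)$ so that $\pi$ is injective on $\{s\neq0\}$ and its Jacobian is comparable to $|s|^{A(E)-1}$. We have
\[
r(z+\pi)=r(z)+r(\pi)+O(|z|\,|\pi|).
\]
So if $|z|\leqslant a\,\delta(z)$, the map $z+\pi$ sends $\{|s|\leqslant\epsilon\,\delta(z)^{1/\mu},\ |y|\leqslant\epsilon\}$ into $\Om$, for a small $\epsilon$ independent of $z$. It sends $\{s=0\}$ to $z$. For $F$ holomorphic on $\Om$, the mean value inequality in $s$ and a change of variables give
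\[
|F(z)|^2\,\delta(z)^{2A(E)/\mu}\leqslant C\|F\|^2_{L^2}.
\]
We conclude by \eqref{eq:lct} and Corollary \ref{cor:rational}.
\end{proof}

\section{Conformal martingales on algebraic sets}\label{sec:mart}

\subsubsection*{Conformal martingales}

A conformal martingale is a continuous martingale $X$ in $\C^N$ whose brackets $\langle X_a,X_b\rangle$ all vanish. Ours are bounded and start from a deterministic point. After a time change, $d\langle X_a,\bar X_b\rangle=\Sigma_{ab}\,dt$ with $\Sigma_t$ a nonnegative Hermitian matrix. We need three standard facts \cite[Chapters IV--VI]{RY}.
\begin{itemize}
\item[(M1)] A holomorphic function of $X$ is a time-changed planar Brownian motion. So it never reaches $0$ from a nonzero value, and it is constant if its real part is.
\item[(M2)] For a real $C^2$ function $u$, the semimartingale $u(X)$ has drift $\sum u_{a\bar b}\Sigma_{ab}\,dt$ and bracket $2\sum u_a u_{\bar b}\Sigma_{ab}\,dt$.
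\item[(M3)] Let $S$ be a real submanifold. Almost surely, for almost every $t$ with $X_t\in S$, the range of $\Sigma_t$ lies in $TS\cap iTS$. This follows from the occupation times formula, applied to local equations of $S$.
\end{itemize}

In this section, $Y$ is an algebraic subset of $\C^N$, $Q$ is a Hermitian form of any signature, and $q(y)=Q(y,y)$. We assume:
\begin{itemize}
\item[(P)] $q\circ\varphi$ is plurisubharmonic for every holomorphic map $\varphi$ from a polydisc to $Y$.
\end{itemize}
A set is \emph{isotropic} if $Q(y-x,y'-x)=0$ for all its points $x,y,y'$. Its complex affine span is then isotropic too.

\begin{theo}\label{theo:rigid}
Let $X$ be a conformal martingale in $Y$ such that $q(X)$ is a martingale. Then almost surely the path of $X$ is isotropic.
\end{theo}

We freely use the basic properties of semialgebraic sets, for which we refer to \cite{BCR}.

\subsubsection*{Leaves}

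A \emph{leaf} is an irreducible isotropic algebraic subset of $Y$. If $\varphi$ is a holomorphic map from a polydisc to $Y$ and $q\circ\varphi$ is pluriharmonic, then by polarization the Zariski closure of the image of $\varphi$ is a leaf.

For $x\in Y$, let $W_x$ be the linear span of the sets $V-x$, where $V$ runs over the leaves through $x$. A linear form $\ell$ vanishes on $W_x$ if and only if, for every isotropic affine subspace $\Pi\ni x$, the function $\ell(\cdot-x)$ vanishes near $x$ on $Y\cap\Pi$. So $W_x$ depends semialgebraically on $x$. Let $\perp$ denote orthogonality for $Q$, and set
\[
\Phi(x)=(x+W_x,\ x+W_x^\perp).
\]
This is a semialgebraic map to pairs of affine subspaces, and its fibers are isotropic. Define a preorder on $Y$ by
\[
x\preceq y\quad\Longleftrightarrow\quad x+W_x\supset y+W_y\ \text{ and }\ x+W_x^\perp\subset y+W_y^\perp.
\]
If $x\preceq y$, then $\dim W_x\geqslant\dim W_y$, with equality only if $\Phi(x)=\Phi(y)$.

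\begin{lemme}\label{lem:comb}
Every leaf $V$ has a nonempty Zariski open subset $V^\circ$ such that $x\preceq y$ for all $x\in V$ and $y\in V^\circ$. In particular, $\Phi$ is constant on $V^\circ$.
\end{lemme}

\begin{proof}
Let $\Pi$ be the affine span of the union of the leaves containing $V$. For $x,y\in V$, we have $\Pi\subset x+W_x$ and $x-y\perp\Pi-y$. So $x\preceq y$ as soon as $y+W_y=\Pi$. It remains to show that the semialgebraic set $\{y\in V:\ y+W_y\not\subset\Pi\}$ is not Zariski dense in $V$.

Suppose it is. Then it contains a connected real analytic semialgebraic manifold $\Gamma$ which is Zariski dense in $V$, and so is every nonempty open subset of $\Gamma$. For $y\in\Gamma$, choose an isotropic affine subspace $\Pi_y$ such that $y$ is in the closure of $(Y\cap\Pi_y)\setminus\Pi$. For $0<s<1$, choose a point $\psi(y,s)$ of this last set with $|\psi(y,s)-y|\leqslant s$. These choices can be made semialgebraic.

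By Puiseux's theorem with parameters \cite{Pa}, there is an integer $\nu$ such that $\psi(y,s^\nu)$ extends analytically across $s=0$, for $y$ in some nonempty open subset of $\Gamma$. Complexifying, we get a holomorphic map $\varphi(a,s)$ from a polydisc of $\C^l\times\C$ to $Y$ with the following properties:
\begin{itemize}
\item[-] the image of $\varphi$ is not contained in $\Pi$;
\item[-] the image of $\varphi(\cdot,0)$ is a Zariski dense subset of $V$;
\item[-] the image of $\varphi(a,\cdot)$ is isotropic when $a$ is real.
\end{itemize}
We claim that $u=q\circ\varphi$ is pluriharmonic. The Zariski closure of the image of $\varphi$ is then a leaf containing $V$ and not contained in $\Pi$, a contradiction.

Write $u=\sum u_k$, with $u_k$ homogeneous of degree $k$ in $(s,\bar s)$. Suppose $u_k$ is the first term which is not pluriharmonic in $(a,s)$. Then $k\geqslant1$, since $V$ is isotropic. By (P) and rescaling in $s$, $u_k$ is plurisubharmonic. Its average over the rotations of $s$ is a plurisubharmonic function $b(a)|s|^k$. We have $b\not\equiv0$, since otherwise the nonnegative form $i\partial\bar\partial u_k$ would have zero average. Hence $b\geqslant0$ and $\log b$ is plurisubharmonic. But $b(a)=0$ for real $a$, because $u(a,\cdot)$ is then harmonic. This is impossible, as open subsets of $\R^l$ are not pluripolar.
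\end{proof}

Two consequences will be needed.
\begin{itemize}
\item[(L1)] If $x$ is in the closure of the fiber of $\Phi$ through $y$, then $x\preceq y$. Indeed, $x$ lies in an irreducible component $V$ of the Zariski closure of this fiber. Such a $V$ is a leaf, and the fiber meets $V^\circ$.
\item[(L2)] If $\Pi$ is an isotropic affine subspace and $x\in Y\cap\Pi$, there is a polynomial equal to $1$ at $x$ and vanishing on $\{y\in Y\cap\Pi:\ x\not\preceq y\}$. Otherwise $x$ would lie in a leaf $V$ in which such points $y$ are Zariski dense, and one of them would be in $V^\circ$.
\end{itemize}

\begin{lemme}\label{lem:monotone}
Let $X$ be a conformal martingale in $Y$. Almost surely, for all $a<b<c$:
\begin{enumerate}
\item if $X[a,b]$ is isotropic, then $X_a\preceq X_b$;
\item if $X[a,b]$ and $X[b,c]$ are isotropic, then so is $X[a,c]$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $\Pi_{s,t}$ be the affine span of $X[s,t]$. The polynomial in (L2) can be chosen as a Borel function of $(x,\Pi)$, since in each degree its defining conditions are semialgebraic. Apply (M1) after time $t$ to the polynomial attached to $(X_t,\Pi_{s,t})$. We obtain that almost surely, for all rational $s<t$ and all $t'\geqslant t$,
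\begin{equation}\label{eq:mono}
\Pi_{s,t}\text{ is isotropic and }X_{t'}\in\Pi_{s,t}\quad\Longrightarrow\quad X_t\preceq X_{t'}.
\end{equation}

Assume that $X[a,b]$ is isotropic. The space $\Pi_{a,t}$ increases with $t$, so there is a subdivision $a=a_0<\dots<a_m=b$ such that it is constant on each $(a_i,a_{i+1})$. For rational $t$ in this interval, $\Pi_{a,t}$ contains $X[t,a_{i+1}]$, and it equals $\Pi_{s,t}$ for rational $s>a$ close to $a$. By \eqref{eq:mono}, $X_t\preceq X_{t'}$ whenever $t\leqslant t'\leqslant a_{i+1}$. As $t$ decreases to $a_i$ through the rationals, $\dim W_{X_t}$ is monotone, so $\Phi(X_t)$ is eventually constant. By (L1), $X_{a_i}\preceq X_t\preceq X_{a_{i+1}}$. This proves the first assertion.

For the second, let $s\in[a,b]$ and $t\in[b,c]$. Then $X_s\preceq X_b\preceq X_t$, so $X_s-X_b\in W_{X_b}^\perp$ and $X_t-X_b\in W_{X_b}$. The two isotropic sets are thus orthogonal to each other.
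\end{proof}

\subsubsection*{Strata}

Let $S\subset Y$ be a real analytic submanifold. Complexifying a parametrization of $S$ and using (P), we see that $q\geqslant0$ on $TS+iTS$. Therefore
\[
\mathcal N=\{\xi\in TS\cap iTS:\ q(\xi)=0\}
\]
is a complex subspace at each point, and it is $Q$-orthogonal to $TS$.

By descending induction on the dimension, choose closed semialgebraic sets $Y=Y_{2N}\supset\dots\supset Y_{-1}=\emptyset$ with the following properties. Each $Y_i\setminus Y_{i-1}$ is empty or a real analytic manifold of dimension $i$. On each of its components $S$, called a stratum, $\dim W_x$ is constant and $\Phi|_S$ is analytic of constant rank. Finally, with $\mathcal D=\ker d(\Phi|_S)$, the spaces $TS\cap iTS$, $\mathcal N$ and $\mathcal D+i\mathcal D$ have constant dimension on $S$.

The next lemma is a variant of the argument of \cite{DF78}. We use Tumanov's theorem \cite{Tu}, cf. also \cite[Chapter VIII]{BER}: near a point of finite type of a generic submanifold, the small analytic discs of class $C^1$ attached to the submanifold cover a set with nonempty interior.

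\begin{lemme}\label{lem:null}
On each stratum, $\mathcal N\subset\mathcal D$.
\end{lemme}

\begin{proof}
By continuity, it is enough to work on a dense open subset of $S$. So we may assume that the Lie algebra generated by the sections of $\mathcal N$ has constant rank, and that its integral manifolds are CR. Let $O$ be a small piece of one of them. It is a generic real analytic submanifold of a complex manifold $V\subset Y$, and it has finite type because $\mathcal N\subset TO\cap iTO$.

The sections of $\mathcal N$ lie in the kernel of the closed form $dd^cq|_S$, hence so do their brackets. So $d^cq|_O$ is closed. It follows that $q|_O$ is locally the real part of a real analytic CR function, whose imaginary part is a primitive of $d^cq|_O$. Extend this function to a holomorphic function $H$ on $V$. Then $u=q-\re H$ is plurisubharmonic on $V$, and $u$ and $du$ vanish along $O$.

By Hopf's lemma, $u$ vanishes on every small disc attached to $O$. By Tumanov's theorem and analyticity, $u\equiv0$; this is obvious if $O$ is open in $V$. So the Zariski closure $V_1$ of $V$ is a leaf. Since $O$ is generic in $V$, the set $O\cap V_1^\circ$ is dense in $O$. By Lemma \ref{lem:comb}, $\Phi$ is constant on $O$.
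\end{proof}

\begin{lemme}\label{lem:plaques}
Each point of a stratum $S$ has a neighborhood $\mathcal U$ in $\C^N$ with an analytic map $e:\mathcal U\to\R^k$ and closed complex submanifolds $V_\alpha\subset\mathcal U$ such that:
\begin{enumerate}
\item $V_\alpha$ is isotropic, $e=\alpha$ on $V_\alpha$, and $V_\alpha$ has holomorphic equations on $\mathcal U$ depending continuously on $\alpha$;
\item each $y\in S\cap\mathcal U$ lies in $V_{e(y)}$, and $e$ and $\Phi$ have the same fibers on $S\cap\mathcal U$.
\end{enumerate}
\end{lemme}

\begin{proof}
We first check that $(\mathcal D+i\mathcal D)\cap TS=\mathcal D$. Let $\xi_1,\xi_2\in\mathcal D$ with $\xi_1+i\xi_2\in TS$. Then $\xi_2\in TS\cap iTS$, and $q(\xi_2)=0$ since the fibers of $\Phi$ are isotropic. So $i\xi_2\in\mathcal N\subset\mathcal D$.

Parametrize $S$ analytically by $\varphi(a,b,\alpha)$, so that the fibers of $\Phi$ are the sets $\{\alpha=\text{const}\}$ and the vectors $\partial_{a_i}\varphi$ form a complex basis of $\mathcal D+i\mathcal D$. Extend $\varphi$ holomorphically in $(a,b)$. Its complex rank in these variables is constant. So the manifold $V_\alpha$ parametrized by $\varphi(a,0,\alpha)$, with $a$ complex, contains the corresponding fiber near the base point. It is isotropic, since it lies in the affine span of that fiber.

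By the first paragraph, $(a,\alpha)\mapsto\varphi(a,0,\alpha)$ is an immersion for complex $a$ and real $\alpha$. So $\alpha$ extends to an analytic map $e$ near the base point. In a small product neighborhood $\mathcal U$, the $V_\alpha$ are holomorphic graphs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rigid}]
We prove by descending induction on $i$ that almost surely, $X[a,b]$ is isotropic whenever it does not meet $Y_i$. This is vacuous for $i=2N$, and for $i=-1$ it is the theorem. Assume it holds for $i$.

Cover $Y_i\setminus Y_{i-1}$ by countably many sets $\mathcal U$ as in Lemma \ref{lem:plaques}, each meeting $Y_i$ only in one stratum $S$. By compactness and the second part of Lemma \ref{lem:monotone}, it suffices to treat an interval with $X[a,b]\subset\mathcal U$. By the induction hypothesis and continuity, the path is isotropic on the closure of each interval where it avoids $S$. Using Lemma \ref{lem:monotone} again, we may assume that $X_a,X_b\in S$.

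Let $(a',b')$ be a component of $\{t\in[a,b]:\ X_t\notin S\}$. Then $X_{a'}\preceq X_{b'}$, and both points are in $S$. So $\Phi(X_{a'})=\Phi(X_{b'})$, and both points lie in the same $V_\alpha$. Let $t\in(a',b')$ be rational. The value $\alpha=e(X_{a'})$ is known at time $t$. Apply (M1) to the equations of $V_\alpha$, from time $t$ until the exit from $\mathcal U$. Since they vanish at time $b'$, they vanish at time $t$. Hence $X[a',b']\subset V_\alpha$ and $e(X)$ is constant on $[a',b']$.

Consider now the times $t$ with $X_t\in S$. As $q(X)$ is a martingale, its drift vanishes. Together with (M3), this shows that for almost all such $t$, the range of $\Sigma_t$ lies in $\mathcal N$. By Lemma \ref{lem:null}, this range is tangent to the complex manifold $V_{e(X_t)}$, on which $e$ is constant. By (M2), the drift and bracket densities of $e(X)$ vanish at these times.

They also vanish on the intervals $(a',b')$. So $e(X)$ is constant on $[a,b]$, and $X[a,b]$ lies in a single $V_\alpha$, which is isotropic.
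\end{proof}

\section{Localization in a boundary strip}\label{sec:loc}

For a conformal martingale $Z$ in $\C^n$, set
\[
\tau(Z)=\E\int_0^\infty(\det\Sigma_t)^{1/n}\,dt .
\]
This is invariant under time changes, and $n\,\tau(Z)\leqslant\E|Z_\infty-Z_0|^2$.

\begin{prop}\label{prop:loc}
Fix $d\geqslant2$ and $\eta>0$. Let $x_j\to0$ and $\delta_j\to0$, and set
\[
\mathcal S_j=\{z:\ |z-x_j|^d\leqslant\delta_j,\ |r(z)|\leqslant\delta_j\}.
\]
Let $T_j$ be the supremum of $\tau$ over the conformal martingales in $\mathcal S_j$, and assume $T_j>0$. Then there are a constant $C$, conformal martingales $Z^j$ in $\mathcal S_j$, unitary matrices $U_j$, and holomorphic polynomials $h_j,f_j,g_j$ of degree at most $d$ converging to a decomposition \eqref{eq:decomp}, such that
\[
\tau(Z^j)\geqslant C^{-1}\delta_j^\eta\,T_j,\qquad |h_j|+|f_j-U_jg_j|^2\leqslant C\delta_j\ \text{ along } Z^j.
\]
\end{prop}

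We first show that plurisubharmonicity passes to limits of varieties, including along the singular locus of the limit.

\begin{lemme}\label{lem:limit}
Let $Y_j\subset\C^N$ be algebraic manifolds of dimension $n$, converging locally in the Hausdorff sense to an algebraic set $Y$ of dimension $n$. Let $R$ be a smooth function on $\C^N$. Assume that for each ball and all large $j$, there are continuous plurisubharmonic functions $u_j$ on the part of $Y_j$ in this ball, with $\sup|u_j-R|\to0$. Then $R\circ\varphi$ is plurisubharmonic for every holomorphic map $\varphi$ from a polydisc to $Y$.
\end{lemme}

\begin{proof}
It suffices to treat a disc $\varphi$, near a dense set of parameters. Choose a linear projection $P:\C^N\to\C^n$ which is finite on $Y$. The graph of $\varphi$ is a component of the curve $\{(t,y):\ y\in Y,\ Py=P\varphi(t)\}$, and it meets the other components in a discrete set.

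For $t_0$ outside the corresponding discrete set of parameters, $\varphi(t_0)$ has a product neighborhood $\mathcal U'\times\mathcal U''$ with two properties. First, $Y$ does not meet $\overline{\mathcal U'}\times\partial\mathcal U''$. Second, for $t$ near $t_0$, $\varphi(t)$ is the only point of $Y$ over $P\varphi(t)$ in this neighborhood.

For large $j$, $Y_j\cap(\mathcal U'\times\mathcal U'')$ is then a branched covering of $\mathcal U'$. The maximum of $u_j$ over its fibers is plurisubharmonic on $\mathcal U'$. Composed with $P\varphi$, it converges uniformly to $R\circ\varphi$ near $t_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
We often omit the index $j$. Set $\rho=\delta^{1/d}$. Let $v:\C^n\to\C^N$ be the vector of all monomials of degree between $1$ and $d$. Choose $C_0$, independent of $j$, such that $v(\mathcal S_j)$ has diameter at most $C_0\rho$.

\smallskip
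\emph{Step 1: an extremal martingale.}
Consider the pairs $(Z,\mathcal C)$, where $Z$ is a conformal martingale in $\mathcal S_j$ and $\mathcal C\subset\C^N$ is a compact balanced convex set with
\[
\delta^2\B\subset\mathcal C\subset C_0\rho\,\B,\qquad v(Z_t)-v(Z_0)\in\mathcal C\ \text{ for all }t.
\]
Let $\beta=4N/\eta$. The quantity $\tau(Z)^\beta/\vol(\mathcal C)$ is bounded on these pairs. Fix a pair which achieves at least half of its supremum. Comparing with the pairs for which $\mathcal C=C_0\rho\B$, and using $\vol(\mathcal C)\geqslant C^{-1}\delta^{4N}$, we get
\[
\tau(Z)\geqslant C^{-1}\delta^\eta\,T_j.
\]

By John's theorem, there is a complex linear map $\Lambda$ with $\Lambda\B\subset\mathcal C\subset2N\Lambda\B$. Set
\[
F(z)=\Lambda^{-1}\bigl(v(z)-v(Z_0)\bigr),\qquad Y_j=F(\C^n),\qquad X=F(Z).
\]
Then $X$ is a conformal martingale in $Y_j\cap2N\B$ starting at $0$.

For stopping times $t_1\leqslant t_2$, let $\tau[t_1,t_2]$ be the contribution of $[t_1,t_2]$ to $\tau(Z)$. Conditionally on the past at $t_1$, this piece of $Z$ forms a pair with the set $2\mathcal C\cap C_0\rho\B$. By extremality,
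\begin{equation}\label{eq:piece}
\tau[t_1,t_2]\leqslant C\,\Prob(t_1<\infty)\,\tau(Z).
\end{equation}
Suppose in addition that $\ell$ is a linear form, known at time $t_1$, such that for some constants $a,\theta>0$,
\begin{equation}\label{eq:slab}
|\ell|\geqslant a,\qquad|\ell\circ\Lambda^{-1}|\leqslant\theta\delta^{-2},\qquad|\ell(X_t-X_{t_1})|\leqslant\theta\ \text{ on }[t_1,t_2].
\end{equation}
Then we may further intersect the set with $\{|\ell\circ\Lambda^{-1}|\leqslant\theta\}$. The result still contains $\delta^2\B$, and its volume is at most $C(\theta/a)^2\vol(\mathcal C)$. Hence
\begin{equation}\label{eq:thin}
\tau[t_1,t_2]\leqslant C(\theta/a)^{2/\beta}\,\tau(Z).
\end{equation}
The constants in \eqref{eq:piece} and \eqref{eq:thin} depend only on $N$ and $\beta$.

\smallskip
\emph{Step 2: rescaling.}
The Taylor polynomial of degree $d$ of $r$ at $x_j$ can be written uniquely as
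\[
a_j+2\re l_j(y)+Q_j(y,y),\qquad y=v(z)-v(Z_0),
\]
with $l_j$ linear and $Q_j$ Hermitian. Since $x_j$ and $Z_0$ tend to $0$, the forms $l_j$ and $Q_j$ converge to those of the Taylor polynomial at $0$. Let
\[
\sigma_j=|a_j|+|l_j\Lambda|+\|\Lambda^*Q_j\Lambda\|.
\]
We claim that $\sigma_j=O(\delta_j)$. Suppose on the contrary that $\sigma_j/\delta_j\to\infty$ along a subsequence. Set $\hat l_j=l_j\Lambda/\sigma_j$ and $\hat Q_j=\Lambda^*Q_j\Lambda/\sigma_j$.

Since $a_j=O(\delta_j)$, we may assume that $(\hat l_j,\hat Q_j)\to(l,Q)\neq(0,0)$. Put $R(y)=2\re l(y)+Q(y,y)$. The $Y_j$ have bounded degree and contain $0$. So we may also assume that they converge to an algebraic set $Y$ of dimension $n$ \cite[\S15]{Chir}.

We check that $(Y,Q)$ satisfies (P). On the preimage by $F$ of a fixed ball, we have $|z-x_j|\leqslant C\rho$. The Taylor remainder is therefore $O(\rho^{d+1})=o(\sigma_j)$ there, so $u=r/\sigma_j$ is bounded and $u-R\circ F\to0$ uniformly. Set
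\[
u_j=u+\rho^{1/2}u^2+\rho^{-3/2}|z-x_j|^2.
\]
Then $u_j-u\to0$ uniformly. By \eqref{eq:levi}, the Levi form of $u_j$ is at least
\[
-C\bigl(|\xi|^2+|\partial u(\xi)||\xi|\bigr)+2\rho^{1/2}|\partial u(\xi)|^2+\rho^{-3/2}|\xi|^2,
\]
which is nonnegative for large $j$. Lemma \ref{lem:limit} gives (P).

\smallskip
\emph{Step 3: the limit martingale.}
Change time so that $\tr\langle X,\bar X\rangle_t=\min(t,\zeta)$ for a stopping time $\zeta$. Then $\E\zeta\leqslant4N^2$, and $X$ is constant after $\zeta$. So the laws of $X$ are tight in $C([0,\infty],\C^N)$.

Any limit $X^\infty$ is a bounded conformal martingale in $Y$ starting at $0$. It satisfies $R(X^\infty)=0$, because $|r(Z)|\leqslant\delta_j=o(\sigma_j)$. Thus $Q(X^\infty,X^\infty)=-2\re l(X^\infty)$ is a martingale. By Theorem \ref{theo:rigid}, $Q(X_s^\infty,X_t^\infty)=0$ for all $s,t$. By (M1), $l(X^\infty)=0$ as well. Consequently
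\begin{equation}\label{eq:proba}
\sup_{s,t}|\hat Q_j(X_s,X_t)|+\sup_t|\hat l_j(X_t)|\longrightarrow0\quad\text{in probability}.
\end{equation}

\smallskip
\emph{Step 4: contradiction.}
Fix $\theta>0$. For each linear form $\ell$ used below, $|\ell\circ\Lambda^{-1}|\leqslant C_\theta/\sigma_j$, because $l_j$, $Q_j$ and $\Lambda$ are bounded. So the second condition of \eqref{eq:slab} holds for large $j$.

If $Q=0$, let $t_1$ be the first time when $|\hat l_j(X_t)|=\theta$. Apply \eqref{eq:thin} on $[0,t_1]$ with $\ell=\hat l_j$, and \eqref{eq:piece} after $t_1$. By \eqref{eq:proba}, $\Prob(t_1<\infty)\to0$.

If $Q\neq0$, fix a unit vector $w$ with $Q(\cdot,w)\neq0$. Let $t_1$ be the first time when the linear form $\hat Q_j(\cdot,X_t)$ has norm $\theta$. On $[0,t_1]$, apply \eqref{eq:thin} with $\ell=\hat Q_j(\cdot,w)$. Next take $\ell=\theta^{-1}\hat Q_j(\cdot,X_{t_1})$, which has norm $1$, and let $t_2$ be the first time after $t_1$ when $|\ell(X_t-X_{t_1})|=\theta$. Apply \eqref{eq:thin} on $[t_1,t_2]$, and \eqref{eq:piece} after $t_2$. By \eqref{eq:proba}, $\Prob(t_2<\infty)\to0$.

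In both cases,
\[
\tau(Z)\leqslant\bigl(C\theta^{2/\beta}+o(1)\bigr)\,\tau(Z)
\]
with $C$ independent of $\theta$. As $\tau(Z)>0$, this is absurd for small $\theta$. The claim is proved.

\smallskip
\emph{Step 5: the unitary matrix.}
View $Q_j$ as a matrix and let $P_\pm=1\pm Q_j/4$, so that $P_+^2-P_-^2=Q_j$. With $y=v(z)-v(Z_0)$, set
\[
h_j=l_j(y),\qquad f_j=P_+y,\qquad g_j=P_-y.
\]
These polynomials converge to a decomposition \eqref{eq:decomp}. For nonnegative matrices, $\|S^{1/2}-T^{1/2}\|\leqslant\|S-T\|^{1/2}$. Hence
\[
\bigl\|\,|P_+\Lambda|-|P_-\Lambda|\,\bigr\|\leqslant\|\Lambda^*Q_j\Lambda\|^{1/2}\leqslant C\delta_j^{1/2}.
\]
The polar decompositions give a unitary $U_j$ with $\|(P_+-U_jP_-)\Lambda\|\leqslant C\delta_j^{1/2}$. We also have $|l_j\Lambda|\leqslant C\delta_j$. Since $y\in2N\Lambda\B$ along $Z$, the proposition follows.
\end{proof}

\section{The lower bound}\label{sec:lower}

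\subsubsection*{Martingales in the strip}

\begin{lemme}\label{lem:kolo}
For any $\kappa>1$, there is $C$ with the following property. If a conformal martingale $Z$ stays in a compact subset of $\B\subset\C^n$ of volume at most $V>0$, then $\tau(Z)\leqslant CV^{1/(n\kappa)}$.
\end{lemme}

\begin{proof}
Choose a smooth positive function $\psi$ on $\B$, at least $1$ on the compact set, with $\int\psi^\kappa\leqslant2V$. By \cite{CKNS}, there is a smooth plurisubharmonic function $u$ on $\B$, zero on the sphere, with $\det(u_{a\bar b})=\psi$. Ko\l odziej's estimate \cite{Ko} gives $\sup|u|\leqslant C\|\psi\|_{L^\kappa}^{1/n}$. By (M2) and the arithmetic-geometric mean inequality,
\[
n\,\tau(Z)\leqslant\E\,u(Z_\infty)-u(Z_0)\leqslant\sup|u|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:strip}
For every $\eta>0$, there are an open ball $\mathcal U$ centered at $0$ and $\delta_0>0$ such that, for $\delta\leqslant\delta_0$, every conformal martingale $Z$ in $\mathcal U\cap\{|r|\leqslant\delta\}$ satisfies $\tau(Z)\leqslant\delta^{\gamma/n-\eta}$.
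\end{prop}

\begin{proof}
Otherwise there are $\delta_j\to0$ and martingales in $\{|z|\leqslant1/j,\ |r|\leqslant\delta_j\}$ with $\tau>\delta_j^{\gamma/n-\eta}$. Fix $d>8/\eta$. Cut such a martingale each time it has moved by $\rho_j=\delta_j^{1/d}$. Its variance is bounded, so the expected number of pieces is $O(\rho_j^{-2})$. Hence there are $x_j\to0$ such that, in the notation of Proposition \ref{prop:loc},
\[
T_j\geqslant C^{-1}\delta_j^{\gamma/n-\eta+2/d}.
\]
Applying that proposition with $\eta/4$, we get martingales $Z^j$ with
\begin{equation}\label{eq:big}
\tau(Z^j)\geqslant C^{-1}\delta_j^{\gamma/n-\eta/2}.
\end{equation}
They stay in $\mathcal S_j\cap\{e^{\psi_j}\leqslant C\delta_j^2\}$, where
\[
\psi_j=\log\bigl(|h_j|^2+|f_j-U_jg_j|^4+|z-x_j|^{2d}\bigr).
\]
Along a subsequence, $U_j\to U$, and $\psi_j$ converges in $L^1_{\rm loc}$ to the function $\log(|h|^2+|f-Ug|^4+|z|^{2d})$. By Corollary \ref{cor:rational}, $\lct(I_U)\geqslant\gamma/2$.

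For $c<\gamma/2$, it follows from (DK) that the integrals of $e^{-c\psi_j}$ over a fixed neighborhood of $0$ are bounded. So $Z^j$ stays in a compact set of volume $O(\delta_j^{2c})$. By Lemma \ref{lem:kolo}, $\tau(Z^j)\leqslant C\delta_j^{2c/(n\kappa)}$. This contradicts \eqref{eq:big} when $c$ is close to $\gamma/2$ and $\kappa$ is close to $1$.
\end{proof}

\subsubsection*{Plurisubharmonic weights}

The following is an elementary form of the control representation of \cite{Ga}.

\begin{lemme}\label{lem:weight}
Let $\mathcal G\subset\C^n$ be a bounded open set such that $\tau(Z)\leqslant T$ for all conformal martingales $Z$ in $\mathcal G$. Then near any compact subset of $\mathcal G$, there is a smooth plurisubharmonic function $\lambda$ with $-T\leqslant\lambda\leqslant0$ and $\det(\lambda_{a\bar b})\geqslant n^{-n}$.
\end{lemme}

\begin{proof}
Let $d\xi$ be the uniform probability measure on the unit sphere. Set $u_0=0$ and
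\[
u_{m+1}(x)=\sup_\Lambda\Bigl(\tfrac1n|\det\Lambda|^{2/n}+\int u_m(x+\Lambda\xi)\,d\xi\Bigr),
\]
the supremum being over the matrices with entries in $\mathbb Q[i]$ such that $x+\Lambda\B\subset\mathcal G$. This is an increasing sequence of Borel functions.

The image by $x+\Lambda(\cdot)$ of Brownian motion stopped on the unit sphere is a conformal martingale with $\tau=\frac1n|\det\Lambda|^{2/n}$. Concatenating $m$ such martingales, with almost optimal matrices chosen measurably, we see that $u_m\leqslant T$.

Let $u=\lim u_m$, and let $\lambda$ be a mollification of $-u$. Near the compact set, for all small rational $\Lambda$,
\[
\int\lambda(x+\Lambda\xi)\,d\xi\geqslant\lambda(x)+\tfrac1n|\det\Lambda|^{2/n}.
\]
By Taylor's formula and density, $\sum\lambda_{a\bar b}(\Lambda\Lambda^*)_{ab}\geqslant|\det\Lambda|^{2/n}$ for all $\Lambda$. Optimizing in $\Lambda$ gives the result.
\end{proof}

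\subsubsection*{The Green function}

Let $G_z$ be the pluricomplex Green function of $\Om$ with pole $z$. We use three known results.
\begin{itemize}
\item[(G1)] $G_z$ is continuous and tends to $0$ at the boundary. It is bounded below by $\log(|\cdot-z|/\operatorname{diam}\Om)$, and $(dd^cG_z)^n$ is a fixed multiple of the Dirac mass at $z$ \cite{De}.
\item[(G2)] For all $t>0$, $K(z)\geqslant e^{-2nt}/\vol\{G_z<-t\}$. This is B\l ocki's sharp form \cite{Bl14} of an estimate of Herbort \cite{He99}.
\item[(G3)] For small $\delta(z)$, we have $\delta(\zeta)\leqslant C\delta(z)|\log\delta(z)|^C$ on $\{\zeta:\ G_z(\zeta)\leqslant-1\}$. This is \cite[Theorem 5.2]{Bl05}, applied with the exhaustion function of \cite{DF77}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{theo:domain}, first assertion]
Let $\eta>0$ be small, and let $\mathcal U$ be given by Proposition \ref{prop:strip}. By (G1), there is $t\geqslant1$ such that $\{G_z\leqslant-t\}\subset\mathcal U$ for all $z$ close to $0$.

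Set $\delta'=\delta(z)^{1-\eta}$. By (G3), for $z$ close to $0$, the compact set $\{G_z\leqslant-t\}$ is contained in $\mathcal G=\mathcal U\cap\{|r|<\delta'\}$. Let $\lambda$ be given by Lemma \ref{lem:weight} for this compact set, with $T=\delta'^{\,\gamma/n-\eta}$.

On $\{G_z<-t\}$, compare $\lambda/T$ with $\max(G_z+t,-2)$. The latter function is the larger one on the boundary, and the strictly smaller one on $\{G_z<-t-1\}$. Its Monge--Amp\`ere mass depends only on $n$. The comparison principle \cite{BT} gives
\[
T^{-n}\vol\{G_z<-t-1\}\leqslant C\int_{\{G_z<-t-1\}}\bigl(dd^c(\lambda/T)\bigr)^n\leqslant C'.
\]
By (G2),
\[
K(z)\geqslant C^{-1}T^{-n}=C^{-1}\delta(z)^{-(1-\eta)(\gamma-n\eta)}.
\]
Since $\eta$ is arbitrary, this is the desired bound. The rationality of $\gamma$ was proved in Corollary \ref{cor:rational}.
\end{proof}

\section{Line bundles}\label{sec:bundles}

We now prove Theorem \ref{theo:bundle}. Let $m=\dim M$. Choose coordinates centered at $x$ and a frame of $L$, both defined near $\B\subset\C^m$, with $\phi(0)=0$. Let $\chi$ be a smooth convex nondecreasing function which vanishes on $[0,1/4]$ and satisfies $\chi(1)>1$. Then
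\[
\Om=\bigl\{(z,w)\in\B\times\C:\ |w|^2e^{\phi(z)}+\chi(|z|^2)<1\bigr\}
\]
is a bounded pseudoconvex domain with smooth boundary.

On the ball $\{\chi(|z|^2)<1\}$, set $\tilde\phi=\phi-\log(1-\chi(|z|^2))$. Let $b_k$ be the supremum of $|F(0)|^2$ over the holomorphic functions on this ball with $\int|F|^2e^{-k\tilde\phi}=1$. Expanding in powers of $w$, we get
\begin{equation}\label{eq:hartogs}
K(0,w)=\frac1\pi\sum_{k\geqslant1}k\,b_k\,|w|^{2k-2}.
\end{equation}

\begin{lemme}\label{lem:compare}
For large $k$, $C^{-1}b_k\leqslant B_k(x)\leqslant Cb_k$.
\end{lemme}

\begin{proof}
The upper bound follows by restriction, since $\tilde\phi\geqslant\phi$. For the lower bound, let $h$ be the given metric and $h_0$ a positively curved metric on $L$. For fixed $k_0$, the metrics $h^{k-k_0}h_0^{k_0}$ are equivalent to $h^k$, uniformly in $k$, and their curvature is at least $k_0$ times that of $h_0$.

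Take $k_0$ large. Cut off a local holomorphic section inside $\{|z|<1/2\}$, where $\tilde\phi=\phi$. Correct it by H\"ormander's estimate \cite{Ho}, with an additional weight equal to $m\log|z|^2$ near $x$. This gives a global section with the same value at $x$, whose norm is at most $C$ times the local norm.
\end{proof}

\begin{lemme}\label{lem:shift}
The number $c$ is rational, and the exponent of $\Om$ at $(0,1)$ is $\gamma=2+c$.
\end{lemme}

\begin{proof}
Write the Taylor polynomial of degree $d$ of $\phi$ in the form \eqref{eq:decomp}, and set $J_U=(f-Ug)^2+\mm^d$ on $\C^m$. The function $\phi-2\re h$ is plurisubharmonic and agrees with $D$ up to degree $d$. By Lemma \ref{lem:ideals} and the proof of Corollary \ref{cor:rational}, $\min_U\lct(J_U)\to c/2$ as $d\to\infty$.

Near $(0,1)$, take $\log w$ as a coordinate and $2\re\log w+\phi$ as a defining function. The ideals $I_U$ are then generated by $J_U$ and by $\log w+h(z)$, which is again a coordinate. So $\lct(I_U)=1+\lct(J_U)$, cf. \cite[Section 2]{DK}, and we conclude by Corollary \ref{cor:rational}.
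\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:bundle}]
Let $E$ be a divisor over $x$, and $\mu\leqslant\ord_ED$ a positive integer. In a frame for which $\phi$ has no pure terms up to degree $\mu$, the function $k\,\phi\circ\pi$ is bounded on $\{|s|\leqslant k^{-1/\mu}\}$. The mean value inequality in $s$, used as in Section \ref{sec:ideals}, gives $B_k(x)\leqslant Ck^{2A(E)/\mu}$. Hence $B_k(x)\leqslant k^{c+o(1)}$, and the upper bound for the sum follows.

For the lower bound, take $|w|^2=e^{-\epsilon}$ in \eqref{eq:hartogs}. By Theorem \ref{theo:domain} and Lemma \ref{lem:shift},
\[
\sum_jj\,b_j\,e^{-j\epsilon}\geqslant\epsilon^{-2-c+o(1)}\qquad\text{as }\epsilon\to0.
\]
Choose $\epsilon=k^{-1+\eta}$. Since $b_j$ grows at most polynomially, the terms with $j>k$ are negligible. So
\[
k\sum_{j\leqslant k}b_j\geqslant k^{(1-\eta)(2+c)-o(1)}.
\]
As $\eta>0$ is arbitrary, Lemma \ref{lem:compare} gives $\sum_{j\leqslant k}B_j(x)\geqslant k^{c+1-o(1)}$. The statement on the upper limit follows.

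Finally, suppose that the norm of a holomorphic frame has a local maximum at $x$. With this frame and a small enough chart, $\tilde\phi\geqslant0$. Then $b_k$ is nondecreasing, so $b_k\geqslant k^{-1}\sum_{j\leqslant k}b_j\geqslant k^{c-o(1)}$.
\end{proof}

\end{document}
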